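\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbf{C}}\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qb}{\overline{\QQ}}\newcommand{\Zb}{\overline{\ZZ}}
\newcommand{\ag}{\mathfrak{a}}\newcommand{\bg}{\mathfrak{b}}
\newcommand{\cg}{\mathfrak{c}}\newcommand{\pg}{\mathfrak{p}}
\newcommand{\qg}{\mathfrak{q}}\newcommand{\tg}{\mathfrak{t}}
\newcommand{\Tr}{\mathrm{Tr}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nr}{N_{\Phi^{\mathrm r}}}
\newcommand{\Ot}{\widetilde{O}}\newcommand{\eps}{\varepsilon}

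\title{A subquadratic CM method for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the reductions over a finite field of the $h$ conjugates of a simple principally polarized abelian variety with maximal complex multiplication in time $h^{1.58}$, in any fixed dimension and without unproved hypotheses. Earlier forms of the CM method go through class polynomials and take time at least quadratic in~$h$. As a tool, we prove that lattice bases can be reduced at essentially the cost of matrix multiplication.
\end{abstract}

\maketitle

\section{Introduction}

An elliptic curve over a finite field with a prescribed endomorphism ring can be obtained by reducing a complex elliptic curve with complex multiplication (CM). One computes the minimal polynomial of its $j$-invariant, the \emph{class polynomial}, and finds a root of it in the finite field. This \emph{CM method} also works in higher dimension, and it is the standard way to construct a curve of genus two with a given zeta function.

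Its drawback is the size of the intermediate result. If the CM point has $h$ conjugates, then its class polynomials have $h$ coefficients of roughly $h$ bits or more, while the answer consists of only $O(h)$ elements of the finite field. Class invariants~\cite{recip} shorten the coefficients by a constant factor. In genus one, Sutherland's algorithms~\cite{sut11,sut12} avoid storing the polynomial over~$\ZZ$, but still take time $h^{2+o(1)}$.

In genus two, write the discriminant of the CM field as $\Delta_1\Delta_0^2$, where $\Delta_0$ is that of its real quadratic subfield. Then $h\le(\Delta_0\Delta_1)^{1/2+o(1)}$. The class polynomials can be computed analytically~\cite{spallek,wamelen}, $p$-adically~\cite{ghkrw}, or by Chinese remaindering~\cite{el}. Streng~\cite{runtime} proved the running time bound $\Ot(\Delta_1^{7/2}\Delta_0^{11/2})$. The algorithm of Enge and Thom\'e~\cite{et} is heuristically quasi-linear in the size of the polynomials, which is the limit for any method that writes them down.

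Our main result (Theorem~\ref{thm:main}) shows that this quadratic barrier can be broken in every dimension. In genus two it gives the running time $(\Delta_0\Delta_1)^{0.79}$, up to a power of the bit size of the finite field (Corollary~\ref{cor:two}).

\subsection{Summary of results}

Let $\omega$ be the exponent of matrix multiplication. We compute all $h$ reduced CM points over $\FF_q$ in time
\begin{equation}\label{eq:time}
O\big(h^{2-1/\omega+\eps}(\log q)^{O(1)}\big).
\end{equation}
As $\omega<2.372$ by~\cite{omega}, the exponent of $h$ can be taken below $1.58$.

We work with modular forms instead of modular functions. Divided by a period, their CM values are algebraic integers with only $h^{o(1)}$ digits. By Shimura's reciprocity law they lie in a module of rank one over a twisted group ring of the class group. Lattice reduction in dimension about $h^{1/\omega}$ yields an element of the dual module, and multiplying by it removes the period. This gives homogeneous coordinates of the CM point that are integers of the class field, and all of whose conjugates have only about $h^{1-1/\omega}$ digits. With these we can compute in the class field modulo a prime.

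Projecting a structured problem to a small block is the idea of Coppersmith's block Wiedemann algorithm~\cite{coppersmith}. Villard~\cite{villard} used it to reach the same exponent $2-1/\omega$ for generic bivariate resultants. That lattices of small dimension can reveal a quotient of two small ring elements is known from attacks on overstretched NTRU~\cite{abd,kf}.

For the exponent in~\eqref{eq:time} we need to reduce $n$-dimensional lattices with $L$-bit data in time $n^{\omega+\eps}L^{1+\eps}$. Such a bound was obtained heuristically by Kirchner, Espitau and Fouque~\cite{kef} and by Ryan and Heninger~\cite{rh}. The best proven bound that we know is $n^{4+\eps}L^{1+\eps}$, by Neumaier and Stehl\'e~\cite{ns}. Theorem~\ref{thm:lattice} proves the heuristic bound, with $L$ bounding the logarithm of the condition number, and with approximation factor $\exp(n(\log n)^{O(1)})$ in place of $\exp(O(n))$.

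\subsection{Overview of content}

Section~\ref{sec:statement} states the results. Section~\ref{sec:rec} contains everything that we need from CM theory, and Sections~\ref{sec:res}--\ref{sec:modp} prove the main theorem. Section~\ref{sec:lattice} treats lattice reduction and is independent of the rest. Section~\ref{sec:app} gives the application to curves.

\section{Definitions and statement of the main results}\label{sec:statement}

\subsection{Complex multiplication}

Fix $g\ge2$. Let $K$ be a CM field of degree $2g$, with different $\mathcal D_K$ and absolute discriminant~$\Delta$, and let $\Phi$ be a primitive CM type. Let $k\subset\CC$ be the reflex field, of degree $d\le 2^g$, and let $N_\Phi$ and $\Nr$ be the type norm and the reflex type norm.

Take a fractional $\OO_K$-ideal $\bg$ and a generator $\xi$ of $(\bg\overline{\bg}\mathcal D_K)^{-1}$ that every $\phi\in\Phi$ maps to the positive imaginary axis. The pair $(\bg,\xi)$ defines a simple principally polarized abelian variety $A=\CC^g/\Phi(\bg)$. For $\ag$ in the group $I$ of fractional ideals of~$k$, let $A_\ag$ be the variety defined by $(\Nr(\ag)^{-1}\bg,N(\ag)\xi)$. Put
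\[I_0=\{\ag\in I:\ \Nr(\ag)=\mu\OO_K\text{ and }\mu\overline\mu=N(\ag)\text{ for some }\mu\in K\},\]
and let $G=I/I_0$ and $h=\#G$. The field of moduli $H$ of $A$ over $k$ is the unramified abelian extension of $k$ with group~$G$, and the class of $\ag$ sends $A$ to~$A_\ag$. See \cite[\S15 and Theorem~18.6]{shimura}, and \cite[Theorems 2.4 and~2.5]{recip} for this explicit form.

\subsection{Coordinates}

Fix Siegel modular forms $F_0,\dots,F_N$ of level one and equal weight~$\nu$, with Fourier coefficients in~$\ZZ$. We require that they are polynomials in the theta constants with half-integral characteristics, and that they define an injective map $\mathcal A_g(\CC)\to\PP^N(\CC)$. Call a prime $p$ \emph{good} if they have no common zero on $\mathcal A_g$ in characteristic~$p$. Let $P\in\PP^N(H)$ be the image of~$A$.

For $g=2$ we can take a basis of the integral forms of a suitable even weight, and then all primes are good \cite{igusa2,fc}. For any $g$ there is a choice for which all odd primes are good. Namely, take the coefficients of the polynomial
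\[\prod_{M\in\Gamma(4,8)\backslash\mathrm{Sp}_{2g}(\ZZ)}\ \sum_{a,b}U_{ab}\,(\vartheta_a\vartheta_b)|M\]
in the variables $U_{ab}$, and split their Fourier coefficients along a basis of $\ZZ[\zeta_8]$. This works because the theta constants $\vartheta_a$ embed the quotient of the Siegel space by $\Gamma(4,8)$ \cite{igusa} and have no common zero in odd characteristic~\cite{mumford}.

\subsection{The main theorem}

Time means bit operations. We assume that $\OO_K$, $\Phi$, $\bg$ and $\xi$ are given by $(\log\Delta)^{O(1)}$ bits, as can be arranged by lattice reduction.

\begin{theorem}\label{thm:main}
Fix $g$, the forms $F_i$, and $\eps>0$. There is a probabilistic algorithm with the following specification.

\noindent\textbf{Input:} $\OO_K$, $\Phi$, $\bg$, $\xi$, a finite field $\FF_q$ of good characteristic, and a ring homomorphism $\OO_k\to\FF_q$ that extends to~$\OO_H$.

\noindent\textbf{Output:} with probability at least $2/3$, the list of the reductions of $P$ in $\PP^N(\FF_q)$ under the $h$ extensions.

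\noindent It takes time $O(h^{2-1/\omega+\eps}(\log q)^{O(1)})$.
\end{theorem}

The condition on the homomorphism says that $\FF_q$ contains the residue field of~$H$. No extension has to be supplied.

\begin{corollary}\label{cor:two}
Given the maximal order of a primitive quartic CM field $K$ and an ordinary Weil $q$-number $\pi$ that generates~$K$, with $q$ prime to~$30$, we can construct a curve of genus two over $\FF_q$ whose Jacobian has Frobenius $\pi$ in expected time $O((\Delta_0\Delta_1)^{0.79}(\log q)^{O(1)})$.
\end{corollary}

The implied constants are ineffective, because we use the Brauer--Siegel theorem. The results are asymptotic, and we have not implemented the algorithms.

\subsection{Lattice reduction}

\begin{theorem}\label{thm:lattice}
For every $\eps>0$ there are a constant $C$ and a deterministic algorithm as follows. Given $L\ge n\ge2$ and an integer $n\times n$ matrix $X$ with $\|X\|,\|X^{-1}\|\le e^L$, it computes in time $O(n^{\omega+\eps}L^{1+\eps})$ a basis $b_1,\dots,b_n$ of $X\ZZ^n$ such that every $x\in X\ZZ^n$ is an integer combination of those $b_i$ that satisfy
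\[|b_i|\le\exp(Cn(\log n)^C)\,|x|.\]
\end{theorem}

\begin{remark}
With the algorithm of~\cite{nsv} in place of Theorem~\ref{thm:lattice}, and $m=\lceil h^{1/5}\rceil$ in Section~\ref{sec:small}, our proof still gives the subquadratic exponent $9/5+\eps$.
\end{remark}

\section{The reciprocity law for modular forms}\label{sec:rec}

\subsection{Conventions}

Tsimerman~\cite{tsimerman} deduced from the averaged Colmez formula \cite{aghm,yz} that $\Delta\le h^{O(1)}$ for large $\Delta$, and that the stable Faltings height satisfies $h_F(A)\le\Delta^{o(1)}$. In particular, only finitely many $A$ have bounded~$h$. We may store $H$ and $P$ for these, and so assume that $h$ is large.

Fix a small $\eps>0$. We write $X\lesssim Y$ if $X\le h^{C\eps}Y$ for large~$h$, with an explicit constant $C$ independent of~$\eps$. Such bounds are available to the algorithm. \emph{With high probability} means with probability $1-o(1)$. The \emph{house} of an algebraic number is the largest absolute value of its conjugates over~$\QQ$.

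For each place $v$ of $k$, let $n_v$ be the local degree, and fix an absolute value $|\cdot|_v$ on $\Qb$ that lies over $v$ and extends a standard one on~$\QQ$. Let $\pg\mid p$ be the kernel of $\OO_k\to\FF_q$, and let $S$ consist of $\pg$ and the infinite places.

\subsection{The Galois action}

\begin{proposition}\label{prop:rec}
There are functions $x_0,\dots,x_N\colon G\to\Zb$, non-zero numbers $t_\sigma\in\Zb$ for $\sigma\in G$ with $t_1=1$, and a positive integer $Q$, such that:
\begin{enumerate}
\item $(x_0(\sigma):\dots:x_N(\sigma))=P^\sigma$, and $\max_i|x_i(\sigma)|_\pg=1$ for all~$\sigma$;
\item for every $\gamma\in\Gal(\Qb/k)$ there are a root of unity $c_\gamma$ and a character $\chi_\gamma$ of $G$ with
\[\gamma(x_i(\sigma))=c_\gamma\chi_\gamma(\sigma)\,x_i(\sigma\gamma),\qquad\gamma(t_\sigma)=\chi_\gamma(\sigma)^{-1}t_\sigma;\]
\item $t_\sigma$ divides $Q$, and $t_\sigma\Zb=\tg_\sigma\Zb$ for an ideal $\tg_\sigma$ of~$\OO_k$;
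\item the houses of $Q$, the $t_\sigma$ and the $x_i(\sigma)$ have logarithm $\lesssim1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the $q$-expansion principle~\cite{fc}, $F_i$ is a rule defined over $\ZZ$ that assigns a value $F_i(A',\eta)$ to a principally polarized abelian scheme with a generator $\eta$ of its invariant $g$-forms. It is homogeneous of degree $-\nu$ in~$\eta$. Over a large number field, $A$ has good reduction everywhere and its N\'eron model has such a generator~$\eta$. As a multiple of $dz_1\wedge\dots\wedge dz_g$, it defines a form on every~$A_\ag$.

For $\cg\in I_0$ with corresponding element~$\mu$, multiplication by $\Phi(\mu)$ shows that
\[F_i(A_{\ag\cg},\eta)=N_\Phi(\mu)^\nu F_i(A_\ag,\eta).\]
As the $F_i$ have no common zero, $t(\cg)=N_\Phi(\mu)^\nu$ is a well-defined homomorphism $I_0\to k^\times$. Extend it to $t\colon I\to\Qb^\times$. Taking $h$th powers shows that $t(\ag)$ generates $N_\Phi(\Nr(\ag))^\nu$, and that all its conjugates have absolute value $N(\ag)^{g\nu/2}$. The number
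\[X_i(\sigma)=t(\ag)^{-1}F_i(A_\ag,\eta)\]
depends only on the class $\sigma$ of~$\ag$. We can take $\ag$ integral and prime to any given rational prime. At that prime $t(\ag)$ is a unit and $A\to A_\ag$ is \'etale. So $X_i(\sigma)$ is integral, and $\max_i|X_i(\sigma)|_\pg=1$ because $p$ is good.

Suppose that $\gamma$ induces the class of $\cg\in I$. The main theorem of complex multiplication gives an $\OO_K$-linear polarized isomorphism $(A,\eta)^\gamma\cong(A_\cg,u\eta)$ for some~$u$. For integral~$\ag$, the variety $A_\ag$ is the quotient of $A$ by its $\Nr(\ag)$-torsion. Hence $(A_\ag,\eta)^\gamma\cong(A_{\ag\cg},u\eta)$ with the same~$u$. This is the first formula of~(2) for the~$X_i$, with $\chi_\gamma=t/\gamma(t)$ and some scalar~$c_\gamma$.

Write $G$ as a product of cyclic groups. For each generator~$\sigma$, and each $2^j$ below its order, choose an integral ideal of norm $\Delta^{O(1)}$ in the class $\sigma^{2^j}$. Every class $\sigma\in G$ contains a product $\ag_\sigma$ of some of these $O(\log h)$ ideals. Let $t_\sigma=t(\ag_\sigma)$, and let $Q$ be the $g\nu$th power of the product of all their norms. This gives all claims on $t_\sigma$ and~$Q$.

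Next we bound the Petersson norm $\|F_i\|(A)=|F_i(Z)|(\det\mathrm{Im}\,Z)^{\nu/2}$, where $Z$ is a period matrix in the Siegel fundamental domain. For the polarization, a non-zero $y\in\bg$ has squared length
\[2\sum_{\phi\in\Phi}|\phi(\xi)||\phi(y)|^2\ge2g\,\Delta^{-1/(2g)}.\]
As $(\mathrm{Im}\,Z)^{-1}$ is the Gram matrix of a sublattice of~$\bg$, Hermite's inequality gives $\det\mathrm{Im}\,Z=O(\Delta^{1/2})$. So $\|F_i\|\le\Delta^{O(1)}$ at all conjugates of all~$A_\ag$. For integral $\ag$ the isogeny $A\to A_\ag$ has degree $N(\ag)^g$, so every complex embedding $\iota$ satisfies
\[|\iota(X_i(\sigma))|=C\,\|F_i\|(A_\ag^\iota)\,\Big(\int_{A^\iota(\CC)}|\eta^\iota\wedge\overline{\eta^\iota}|\Big)^{-\nu/2}\]
with a constant~$C$. Let $M_\iota=\max_{i,\ag}\|F_i\|(A_\ag^\iota)$, which depends only on $\iota|_k$. The Weil height of the projective point $X=(X_i(\sigma))_{i,\sigma}$ therefore satisfies
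\begin{equation}\label{eq:height}
0\le\mathrm{ht}(X)\le\nu h_F(A)+\frac1d\sum_{\iota\colon k\to\CC}\log M_\iota+O(1)\lesssim1.
\end{equation}

It remains to rescale~$X$. Choose $i$ with $X_i\ne0$ and scale so that $\prod_\sigma X_i(\sigma)=1$. Then every $c_\gamma$ is a root of unity, so the maximum norm of $X$ at a place of $\Qb$ depends only on the place of $k$ below it. By the finiteness of the class number and Dirichlet's unit theorem, we can scale further by a root of an element of $k^\times$ so that this norm is $1$ at all finite places, and its logarithm is within $1$ of $\mathrm{ht}(X)$ at all infinite places. The $c_\gamma$ remain roots of unity. Let $x$ be the result.
\end{proof}

\subsection{Computing the values}

\begin{proposition}\label{prop:eval}
With high probability, we can compute $G$ as a product of cyclic groups, and the ideals~$\tg_\sigma$, in time $\lesssim h$. We can then compute all $t_\sigma$ and $c\,x_i(\sigma)$ to $L$ bits in time $\lesssim hL^{1+o(1)}$. Here $c$ is a fixed unknown complex number with $|\log|c||\lesssim1$.
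\end{proposition}

\begin{proof}
Let $Y$ be a sufficiently large fixed power of~$\Delta$. By the Brauer--Siegel theorem and Landau's bound for character sums, there are $Y\Delta^{o(1)}$ integral ideals of $k$ of norm at most~$Y$, and they are equidistributed in the class group. Choose a random integer up to~$Y$, factor it in expected time $Y^{o(1)}$~\cite{dixon}, and list the $Y^{o(1)}$ ideals of that norm. With probability $\Delta^{-o(1)}$ one of them lies outside a given proper subgroup. So $h^\eps$ trials yield generators with high probability.

Two ideals have the same class in $G$ exactly when their pairs differ by a scaling $(\bg',\xi')\mapsto(\mu\bg',\xi'/\mu\overline\mu)$. Scaling so that $1$ is a shortest vector leaves $O(1)$ choices. Thus lattice reduction in fixed dimension gives, in polynomial time, a canonical label for each class and the element $\mu$ for each ideal in~$I_0$. We can then enumerate~$G$, keeping representatives of norm $\Delta^{O(1)}$. The $t_\sigma$ follow by extracting roots in the $O(\log h)$ defining relations between the ideals chosen above.

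Lattice reduction also gives a symplectic basis $(\Omega_1\,|\,\Omega_2)$ for $A_{\ag_\sigma}$ with $Z=\Omega_2^{-1}\Omega_1$ reduced. Indeed, completing a shortest vector to a hyperbolic pair and recursing leads into a fixed Siegel set, and a bounded search finishes. Elkies and Kieffer~\cite{ek} evaluate the theta constants to $L$ bits in time $L^{1+o(1)}$, uniformly for reduced~$Z$. So we can compute the numbers
\[\mathrm{covol}(\Phi(\bg))^{\nu/2}\,t_\sigma^{-1}\det(\Omega_2)^{-\nu}F_i(Z).\]
They are proportional to the $x_i(\sigma)$ and have absolute values $\|F_i\|(A_{\ag_\sigma})$. Finally, \eqref{eq:height} and the upper bounds on all $M_\iota$ give $|\log M_\iota|\lesssim1$, which bounds~$c$.
\end{proof}

\section{Resolvents}\label{sec:res}

\subsection{The spaces $V_n$}

For $n\in\ZZ$, let $V_n$ be the $k$-vector space of functions $f\colon G\to\Qb$ with
\[\gamma(f(\sigma))=(c_\gamma\chi_\gamma(\sigma))^nf(\sigma\gamma)\qquad\text{for all }\gamma\in\Gal(\Qb/k).\]
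Then $x_i\in V_1$ and $V_nV_{n'}\subset V_{n+n'}$, and a non-zero element of $V_n$ vanishes nowhere. We identify $V_0$ with $H$ by $f\mapsto f(1)$. Each $V_n$ is a line over~$H$, and $\langle e,f\rangle=\sum_\sigma e(\sigma)f(\sigma)$ is a perfect pairing $V_{-n}\times V_n\to k$. We call $f$ \emph{integral} if its values lie in~$\Zb$.

By Proposition~\ref{prop:rec}(2), the operators $(T_\tau f)(\sigma)=t_\tau^nf(\sigma\tau)$ preserve~$V_n$. For a character $\psi$ of~$G$, define the \emph{resolvent} $\hat f(\psi)=\sum_\sigma\psi(\sigma)^{-1}f(\sigma)$. For $f\in V_n$ and any function~$e$, expanding both sides gives
\begin{equation}\label{eq:id}
\sum_\tau t_\tau^{-n}\psi'(\tau)^{-1}\,\widehat{e\,T_\tau f}(\psi)=\hat e(\psi/\psi')\,\hat f(\psi').
\end{equation}
For $\psi=1$ the resolvent on the left is $\langle e,T_\tau f\rangle$. Moreover, $\gamma(\hat f(\psi))$ is a root of unity times $\hat f(\psi^\gamma)$, where the character $\psi^\gamma$ is defined by
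\begin{equation}\label{eq:act}
\psi^\gamma(\sigma)\,t_\sigma^n=\gamma(\psi(\sigma)\,t_\sigma^n).
\end{equation}
So $\prod_\sigma f(\sigma)$ and $\prod_\psi\hat f(\psi)$ have powers in~$k$. If non-zero, they satisfy the product formula for our absolute values.

Put $\|f\|_v=\max_\sigma|f(\sigma)|_v$. The \emph{size} of a finite family of such functions is
\[\sum_vn_v\log\max\big(1,\max_f\|f\|_v\big).\]
By the product formula, a non-zero $f\in V_n$ of size $L$ satisfies
\begin{equation}\label{eq:liou}
\|f\|_v\ge e^{-L}\qquad\text{for every }v.
\end{equation}
As $H/k$ is unramified, a family of size $L$ in $H$ has a common denominator at most~$e^L$.

\subsection{Numerical computation}\label{ssec:num}

All functions that we construct arise from the $x_i$ by $\lesssim1$ pointwise operations and Fourier transforms on~$G$. We divide only by the $t_\sigma$ and by resolvents for which we prove lower bounds. If $L$ bounds the sizes and the logarithms of the inverses of these divisors, then $\lesssim L$ guard bits suffice. So the fast Fourier transform gives all values to $L$ bits in time $\lesssim hL^{1+o(1)}$. The constant $c$ of Proposition~\ref{prop:eval} multiplies elements of $V_n$ by~$c^n$, and does not affect~$V_0$.

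We compute only in the given embedding of~$k$. To access traces, choose by lattice reduction a non-zero $\kappa_0\in\OO_k$ of house $\Delta^{O(1)}$ that has absolute value at most $1/2$ at all other infinite places. For $y\in k$ of house at most $e^L$ we have
\begin{equation}\label{eq:trace}
|\Tr_{k/\QQ}(\kappa_0^jy)-2\,\mathrm{Re}(\kappa_0^jy)|\le d\,2^{-j}e^L.
\end{equation}
In particular, we can recognize an element of $k$ of size $L$ exactly from $\lesssim L$ bits in quasi-linear time: apply \eqref{eq:trace} and continued fractions to its products with a basis of~$\OO_k$.

\subsection{Elements with almost coprime resolvents}

A \emph{random combination} is a linear combination whose coefficients are independent and uniform in $\{0,\dots,2h^2-1\}$.

\begin{lemma}\label{lem:rand}
Let $y$ be a random combination of numbers $y_j\in\Qb$, and let $Y=\max|y_j|_v$. Then $|y|_v\ge Y/(4h^2)$ except with probability at most $1/(2h^2)$. If $v$ is finite, then $|y|_v=Y$ with probability at least $1/2$.
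\end{lemma}

\begin{proof}
Fix all coefficients but that of a largest~$y_j$. A non-zero integer $a$ has $|a|_v\ge1/|a|$, so the first inequality fails for at most one value of that coefficient. The equality cannot fail for two consecutive values.
\end{proof}

\begin{lemma}\label{lem:normal}
There is an explicit $n_0=O(\log^2h)$ with the following property. If $y$ is a random combination of the $T_\tau x_i$, then with high probability all resolvents of $u=y^{n_0}$ are non-zero.
\end{lemma}

\begin{proof}
Let $X$ be the set of $\psi$ with $\hat x_i(\psi)\ne0$ for some~$i$. It is stable under the action \eqref{eq:act} for $n=1$. If all $\psi\in X$ agree at~$\sigma$, then $P^\sigma=P$, so $\sigma=1$. Hence we can choose $r\le1+\log_2h$ elements of $X$ that do not all agree at any $\sigma\ne1$. Let $\mu$ be the average of the uniform measures on their Galois orbits.

Fix $\sigma\ne1$. On each orbit, $\psi(\sigma)$ is uniformly distributed over the values that it takes. So under $\mu$ it takes no value with probability above $1-1/(2r)$. For independent samples $\psi,\psi'$, the root of unity $\zeta=\psi(\sigma)/\psi'(\sigma)$ is thus different from $1$ with probability at least $1/(2r)$, and its distribution is invariant under $\Gal(\Qb/k)$.

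If $\zeta\ne1$, then $1-\zeta$ is a non-zero algebraic integer of house at most~$2$. So the absolute values of its conjugates over $k$ have geometric mean at least $2^{1-d}$. Therefore
\[\Big|\sum_\psi\mu(\psi)\psi(\sigma)\Big|^2=1-\tfrac12\mathbf E|1-\zeta|^2\le1-4^{-d}/r.\]
By Fourier inversion, the $n_0$-fold convolution of $\mu$ is positive everywhere for a suitable $n_0=O(\log^2h)$. So every character is a product of $n_0$ elements of~$X$.

Over $\Qb$, the $T_\tau x_i$ span the same space as~$X$. By polarization, the $n_0$th powers of the elements of this space span all functions on~$G$. Hence each $\hat u(\psi)$ is a non-zero polynomial of degree $n_0$ in the coefficients of~$y$, and vanishes with probability at most $n_0/(2h^2)$.
\end{proof}

Fix such a~$u$. Put $n=2n_0$ and $s=\lceil2\log_2h\rceil$. Let $f_0,\dots,f_s\in V_n$ be independent random combinations of the functions $u\,T_\tau u$. They are integral and of size $\lesssim1$.

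\begin{proposition}\label{prop:coprime}
With high probability, the following hold.
\begin{enumerate}
\item For all $v\in S$ and all $\psi$, we have $-\log|\hat f_0(\psi)|_v\lesssim1$.
\item There are numbers $\Gamma_v\ge1$ for the finite places, with $\sum_vn_v\log\Gamma_v\lesssim1$, such that every function $e$ satisfies
\[\|e\|_v\le\Gamma_v\max_{i,\tau}|\langle e,T_\tau f_i\rangle|_v.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m_v$ be the largest number such that $|\hat u(\psi)|_v\ge m_v$ for more than half of the characters. Then at least half of the resolvents have absolute value at most~$m_v$. All resolvents are integral, and their houses have logarithm $\lesssim1$. The product formula for $\prod_\psi\hat u(\psi)$ therefore gives
\[\sum_vn_v|\log m_v|\lesssim1.\]
Two sets that each contain more than half of the characters must meet. So for every $\psi$ there is a $\psi'$ with $|\hat u(\psi/\psi')\hat u(\psi')|_v\ge m_v^2$. Put $C_v(\psi)=\max_\tau|\widehat{u\,T_\tau u}(\psi)|_v$. By \eqref{eq:id} we get
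\[C_v(\psi)\ge m_v^2|Q|_v^{n_0}\quad(v\text{ finite}),\qquad-\log C_v(\psi)\lesssim1\quad(\text{all }v).\]
Part~(1) now follows from Lemma~\ref{lem:rand} and a union bound.

Fix $f_0$ satisfying~(1). For finite~$v$, call $\psi$ \emph{exceptional} if $\max_i|\hat f_i(\psi)|_v<C_v(\psi)$. By Lemma~\ref{lem:rand} this has probability at most $2^{-s}\le h^{-2}$. Let $E_v$ be the sum of $-\log|\hat f_0(\psi)|_v$ over the exceptional~$\psi$. By the product formula for $\prod_\psi\hat f_0(\psi)$, the expectation of $\sum n_vE_v$ is $\lesssim1/h$. So this sum is at most $1$ with high probability. For every $\psi$ we have
\[\max_i|\hat f_i(\psi)|_v\ge m_v^2|Q|_v^{n_0}\exp(-E_v).\]
Now \eqref{eq:id} and Fourier inversion give~(2) with $\Gamma_v=m_v^{-2}|hQ^{n+n_0}|_v^{-1}\exp(E_v)$.
\end{proof}

\section{Small integers of the class field}\label{sec:small}

Put $m=\lceil h^{1/\omega}\rceil$ and $B=h/m$, so that $m=O(B)$. This section proves the following.

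\begin{proposition}\label{prop:small}
With high probability, we can find in time $\lesssim hB$ elements $\theta,\alpha_0,\dots,\alpha_N\in\OO_H$ of size $\lesssim B$, computable as in Section~\ref{ssec:num}, such that $P=(\alpha_0:\dots:\alpha_N)$ and
\[-\log|\hat\theta(\psi)|_v\lesssim B,\qquad-\log\max_i|\alpha_i(\sigma)|_\pg\lesssim B\]
for all $v\in S$, all $\psi$ and all~$\sigma$.
\end{proposition}

\subsection{The denominator ideal}

Identify the operator $T_\tau$ on $V_n$ with $t_\tau^n[\tau]\in\Qb[G]$. Then $\mathcal R=\bigoplus kT_\tau$ is a commutative $k$-algebra, and
\[R=\mathcal R\cap\Zb[G]=\bigoplus_\tau\tg_\tau^{-n}T_\tau\]
is an order in it. We use the $\ZZ$-basis of $R$ given by reduced bases of these ideals. Let $\pi\colon\mathcal R\to k$ be the coefficient of~$T_1$. The dual of $R$ for the pairing $\Tr_{k/\QQ}\,\pi(ab)$ is $\mathcal D_k^{-1}R$. Let $\Delta_k$ be the absolute discriminant of~$k$.

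As no resolvent of $f_0$ vanishes, $V_n$ is free over $\mathcal R$ with basis~$f_0$. Write $f_i=r_if_0$. Extending characters linearly, we have $\psi(r_i)=\hat f_i(\psi)/\hat f_0(\psi)$. So we can compute $r_i$ numerically, and the houses of its coefficients have logarithm $\lesssim1$.

Let $\kappa=\kappa_0^j$, with an exponent $j\lesssim B$ to be chosen below. Define
\[\varphi(a)=\Tr_{k/\QQ}\,\pi(\kappa a),\qquad\mathcal M=\sum_iRr_i,\qquad\qg=\{a\in R:\varphi(a\mathcal M)\subset\ZZ\}.\]
Then $\qg$ is an ideal of~$R$. The products of the $r_i$ with the basis of $R$ will be called the \emph{generators} of~$\mathcal M$. For a real number~$y$, we write $\|y\|$ for its distance to~$\ZZ$.

\begin{lemma}\label{lem:gap}
The following bounds hold uniformly in~$\kappa$.
\begin{enumerate}
\item We have $\log[R:\qg]\lesssim h$.
\item For $a\in R\setminus\qg$, some generator $z$ has $-\log\|\varphi(az)\|\lesssim1$.
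\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be the module of integral elements of~$V_n$, and let $M_0=\bigoplus\OO_kT_\tau f_0$. The group $R/\qg$ embeds in the character group of $\mathcal M/R$, and $M_0\subset Rf_0\subset\mathcal Mf_0\subset M$. So $[R:\qg]\le[M:M_0]$. Put $\Theta=\det((T_\tau f_0)(\sigma))_{\tau,\sigma}\ne0$. If $h$ elements of $M$ have coordinate matrix $C$ in the basis $T_\tau f_0$, then $\Theta\det C$ is integral. Hence $[M:M_0]$ is at most the $d$th power of the house of~$\Theta$. This proves~(1).

Suppose that $\|\varphi(az)\|\le\delta$ for all generators. Rounding the coordinates of $\kappa ar_i$ in the dual basis gives $y_i\in\mathcal D_k^{-1}R$ such that the coefficients of $\kappa ar_i-y_i$ have house at most $\delta e^{L}$, with $L\lesssim1$. The function
\[\Delta_k(\kappa ar_i-y_i)f_0=\Delta_k(\kappa af_i-y_if_0)\]
is integral. For a suitable $\delta$ with $-\log\delta\lesssim1$, its values have house below~$1$, so it is zero. Then $\kappa ar_i=y_i$ for all~$i$, and $a\in\qg$.
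\end{proof}

A \emph{Gaussian element} $z\in\mathcal M$ is a combination of the generators with independent integer coefficients, where $l$ has probability proportional to $\exp(-l^2/W^2)$. By Poisson summation, the Fourier transform of this distribution at $y$ is $O(\exp(-W^2\|y\|^2))$. By Lemma~\ref{lem:gap} we can therefore choose $W$ with $\log W\lesssim1$ such that
\begin{equation}\label{eq:gauss}
|\mathbf E\,\mathbf e(\varphi(az))|\le[R:\qg]^{-1}\qquad\text{for all }a\in R\setminus\qg,
\end{equation}
where $\mathbf e$ is the standard character of $\mathbf R/\ZZ$. Rejection sampling produces $z$ in time $\lesssim h$, up to statistical distance~$h^{-2}$.

\subsection{Finding a denominator}

\begin{lemma}\label{lem:den}
With high probability, we can find in time $\lesssim hB$ a non-zero $a\in R$ such that $la\in\qg$ for some integer $1\le l\le128h^2$. The houses of its coefficients have logarithm $\lesssim B$.
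\end{lemma}

\begin{proof}
Fix a subset $\Sigma\subset G$ with $m$ elements that contains~$1$. We identify $c\in\ZZ^\Sigma$ with $\sum c_\tau T_\tau\in R$. By Lemma~\ref{lem:gap}(1) and the pigeonhole principle, there is a non-zero $c^*\in\ZZ^\Sigma\cap\qg$ with entries bounded by some $V_0$ with $\log V_0\lesssim B$. Fix a character $\psi_0$ with $\psi_0(c^*)\ne0$.

Let $\rho$ be the approximation factor of Theorem~\ref{thm:lattice} in dimension~$3m$, and put $V=\lceil12m^3h^2V_0\rho\rceil$. Then $\log V\lesssim B$. Let $\mathcal B\subset\ZZ^\Sigma$ be the box with entries bounded by~$V$. For $a\in R$, let $\Lambda(a)$ be the number of classes modulo $\qg$ that meet~$a\mathcal B$.

We start with $a=1$ and repeatedly replace $a$ by $ac$, where $c\in\mathcal B$ satisfies
\begin{equation}\label{eq:step}
\psi_0(c)\ne0\qquad\text{and}\qquad\Lambda(ac)\le8h\,\Lambda(a)^{1/2}.
\end{equation}
After $O(\log h)$ steps we have $a\ne0$ and $\Lambda(a)\le128h^2$. Then two of the elements $0,a,\dots,128h^2a$ are congruent modulo~$\qg$, as required.

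To find~$c$, draw Gaussian elements $z_1,z_2$. Say that $c\in\mathcal B$ \emph{passes} if
\[\|\varphi(acT_\tau z_i)\|\le1/(6mV)\qquad\text{for all }\tau\in\Sigma\text{ and }i=1,2.\]
For fixed~$c$, let $\mathcal S(z)$ be the sum of $\mathbf e(\varphi(bz))$ over representatives $b$ of the $\Lambda(ac)$ classes that meet $ac\mathcal B$. By \eqref{eq:gauss} we have $\mathbf E|\mathcal S|^2\le2\Lambda(ac)$. If $c$ passes, then $\|\varphi(bz_i)\|\le1/6$ for all these~$b$, so $|\mathcal S(z_i)|\ge\Lambda(ac)/2$. Hence $c$ passes with probability at most $(8/\Lambda(ac))^2$.

Both $\Lambda(ac)$ and the property of passing depend only on $ac$ modulo~$\qg$, for which there are $\Lambda(a)$ possibilities. So except with probability~$h^{-2}$, \emph{every} $c$ that passes satisfies the inequality in~\eqref{eq:step}.

Put $U=12m^2V^2$. Compute an $m\times2m$ matrix $J$ with integer entries in $[0,U]$ such that $J/U$ approximates the numbers $\varphi(aT_\sigma T_\tau z_i)$ modulo $1$ to within $1/U$. Here the rows are indexed by $\sigma\in\Sigma$ and the columns by $(\tau,i)$. Consider the lattice
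\[\{(c,\ cJ-Uy):c\in\ZZ^m,\ y\in\ZZ^{2m}\}.\]
If a vector in it has length at most~$V$, then its component $c$ lies in $\mathcal B$ and passes. As $c^*\in\qg$, the lattice contains a vector of length at most $2m^2V_0$ with component~$c^*$.

Apply Theorem~\ref{thm:lattice}, and take a random combination of the basis vectors of length at most $2m^2V_0\rho$. It has length at most~$V$. These basis vectors span the vector belonging to~$c^*$, so $\psi_0(c)\ne0$ except with probability $1/(2h^2)$. This gives~\eqref{eq:step}.

Each number $\pi(aT_\sigma T_\tau z_i)$ is $t_\sigma^nt_\tau^n$ times a coefficient of $az_i$, so Fourier transforms give all of them to $\lesssim B$ bits in time $\lesssim hB$. Their houses have logarithm $\lesssim B$, independently of~$\kappa$. We choose $\kappa$ so that \eqref{eq:trace} gives $J$ to the required accuracy. The lattice reduction takes time $\lesssim m^\omega B=O(hB)$.
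\end{proof}

\subsection{Removing the period}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Take $a$ from Lemma~\ref{lem:den}, and define $\lambda\in V_{-n}$ by $\langle\lambda,rf_0\rangle=\pi(\kappa ar)$ for $r\in\mathcal R$. By \eqref{eq:id} we have
\[\hat\lambda(\psi^{-1})=\kappa\,\psi(a)/\hat f_0(\psi).\]
This shows that $\lambda\ne0$, allows us to compute it, and bounds it at the infinite places. As $la\in\qg$, we have $l\Delta_k\langle\lambda,T_\tau f_i\rangle\in\OO_k$. So Proposition~\ref{prop:coprime}(2) bounds $\lambda$ at the finite places, and $\lambda$ has size $\lesssim B$.

Replace $\lambda$ by a random combination of the $T_\tau\lambda$. By \eqref{eq:liou} and Lemma~\ref{lem:rand}, we may then assume $-\log|\lambda(\sigma)|_\pg\lesssim B$ for all~$\sigma$. Let $y_0$ be a random combination of the~$x_i$, and let $y_1$ be one of the $T_\tau f_0$. Put
\[\alpha_i=\lambda y_0^{n-1}x_i\in H,\qquad\theta=\lambda y_1\in H.\]
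The bound for the $\alpha_i$ follows from Proposition~\ref{prop:rec}(1) and Lemma~\ref{lem:rand}. For~$\theta$, apply \eqref{eq:id} to $e=\lambda$ and $f=f_0$, with $\psi'$ chosen to make $|\hat\lambda(\psi/\psi')|_v$ maximal. By \eqref{eq:liou} and Proposition~\ref{prop:coprime}(1), this gives $-\log\max_\tau|\widehat{\lambda T_\tau f_0}(\psi)|_v\lesssim B$ for $v\in S$. Lemma~\ref{lem:rand} then gives the bound for~$\hat\theta$.

It remains to compute a common denominator. Each of our $N+2$ elements has the form $\alpha=\lambda y$ with $y$ integral. Choose $r\lesssim1$ with $2^{r/d}\ge\Gamma_v$ for all finite~$v$. The numbers $\langle\lambda\alpha^r,T_\tau f_i\rangle\in k$ form a family of size $\lesssim B$. Compute them exactly, and let $D$ be their least common denominator. Then $\log D\lesssim B$, and $\|D\lambda\alpha^r\|_v\le\Gamma_v$ for all finite~$v$.

If $|\alpha(\sigma)|_v>1$, then $|\lambda(\sigma)|_v\ge|\alpha(\sigma)|_v\ge2^{1/d}$, because $H/k$ is unramified. In that case
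\[|D\alpha(\sigma)|_v\le\Gamma_v\,|\alpha(\sigma)|_v^{-r}\le1.\]
So $D\alpha$ is integral. Multiplying all elements by the product of these $N+2$ integers preserves the bounds.
\end{proof}

\section{Reduction modulo a prime}\label{sec:modp}

In this section, time bounds also suppress factors $(\log q)^{O(1)}$. Let $B_1\lesssim B$ be at least $B$ and at least all bounds in Proposition~\ref{prop:small}. We work modulo a power $p^a$ with $a\log p$ of size $C(B_1+\log h\log p)$, for a large constant~$C$.

\subsection{Arithmetic}

Represent $z\in\OO_H$ exactly by the vector $(\langle z,T_\tau\theta\rangle)_\tau\in\OO_k^G$. By \eqref{eq:id} and the lower bounds on~$\hat\theta$, Fourier transforms convert between this vector and the complex values $z(\sigma)$. So for elements of size $O(a\log p)$ we can compute exact products and traces in time $\lesssim hB$.

We can reduce modulo $p^a$ in the same time. Write $z=\sum z_\tau T_\tau\theta$ with $z_\tau\in k$. The $z_\tau$ solve a linear system with the known matrix $(\langle T_\sigma\theta,T_\tau\theta\rangle)$, which the Fourier transform diagonalizes with eigenvalues $\hat\theta(\psi)\hat\theta(\psi^{-1})$. So we can approximate the $z_\tau$ in every embedding of~$k$. Round them to $p^a\OO_k$ and subtract the corresponding element from~$z$. What remains has house at most $p^ae^{O(B_1)}$.

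Let $k'$ be the unramified extension of $k_\pg$ with residue field~$\FF_q$. By assumption,
\[\mathcal A=\OO_H\otimes_{\OO_k}\OO_{k'}\cong\OO_{k'}^{\,h}.\]
We approximate elements of $\mathcal A$ by polynomials over~$\OO_H$, modulo a monic lift of a polynomial that defines $\FF_q$ over $\OO_k/\pg$. To divide an element of $\pg\mathcal A$ by a uniformizer, we multiply it by a fixed small $\varpi\in\pg^{-1}\setminus\OO_k$.

Let $|z|$ be the largest absolute value of a coordinate of $z\in\mathcal A$. By \eqref{eq:id} and the bound on $|\hat\theta|_\pg$, we have
\begin{equation}\label{eq:norm}
h^{-1}e^{-B_1}|z|\le\max_\tau|\langle z,T_\tau\theta\rangle|_\pg\le|z|.
\end{equation}
If $|z|\ge e^{-O(B_1)}$, then we can find $|z|$ exactly. Square repeatedly, each time multiplying by the largest power of $\varpi$ that \eqref{eq:norm} guarantees to keep the result integral, and reducing modulo~$p^a$. The reductions do not change the norm, as $p^{-a}$ is smaller. After $j$ steps we know $2^j\log|z|$ to within $O(B_1)$, so $O(\log h)$ steps suffice.

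\subsection{Splitting the algebra}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first find a primitive idempotent of~$\mathcal A$. Suppose that we know an idempotent $e$ modulo~$p^a$, starting with $e=1$. Its trace is the number $r$ of coordinates in its support. If $r\ge2$, then we split $e$ as follows.

Apply \eqref{eq:norm} to the difference of two primitive idempotents below~$e$. By Lemma~\ref{lem:rand}, a random combination $y$ of the $T_\tau\theta$ then has two coordinates in the support at distance at least $e^{-O(B_1)}$, except with probability $1/(2h^2)$. So $z=e\cdot(ry-\Tr(ey))$ has trace zero and norm at least $e^{-O(B_1)}$. Scale it to have $|z|=1$. Its $r$ coordinates on the support sum to zero and one of them is a unit. Hence two of them are at distance at least $|r|_\pg\ge1/h$.

If these coordinates are all congruent modulo~$\pg$, then the map $z\mapsto\varpi(z^q-z)$ multiplies their mutual distances by $|\varpi|_\pg\ge2^{1/d}$. So one of the first $O(\log h)$ iterates $z$ is not constant modulo $\pg$ on the support.

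We now use the splitting step of Cantor and Zassenhaus~\cite{cz}. For random $b\in\FF_q$, form the following idempotent modulo~$\pg$:
\[\tfrac12(w^2+w)\ \text{ with }w=(z+be)^{(q-1)/2}\quad(q\text{ odd}),\qquad\sum_{2^j<q}(bz)^{2^j}\quad(q\text{ even}).\]
For non-constant~$z$, it differs from $0$ and $e$ with probability at least $1/3$. Lift it modulo $p^a$ by the Newton iteration $e'\mapsto3e'^2-2e'^3$, and compute its trace. With $O(\log h)$ trials for each iterate we find a proper splitting $e=e'+e''$, except with probability~$1/h$. We continue with the part of smaller trace.

After at most $\log_2h$ splittings, $e$ is primitive. The vectors $(\langle e,T_\tau\alpha_i\rangle)_i$ for $\tau\in G$ are then homogeneous coordinates of the images of $P$ under the $h$ embeddings $H\to k'$. Fourier transforms give them modulo~$p^a$. By Proposition~\ref{prop:small}, each has a coordinate of absolute value at least $e^{-B_1}$, so we can scale it and reduce it modulo~$\pg$.

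We have used $(\log h\log q)^{O(1)}$ operations in~$\mathcal A$. The total time is $\lesssim hB\le h^{2-1/\omega}$, and all steps together succeed with high probability. Taking $\eps$ small enough proves the theorem.
\end{proof}

\section{Proof of the bound for lattice reduction}\label{sec:lattice}

The notation of this section is independent of the previous ones, and $\Ot$ suppresses factors $O(L^\eps)$ for arbitrarily small~$\eps$. As in \cite{ns,kef,rh}, we recursively reduce overlapping blocks, and as in~\cite{hps} we treat this as a diffusion. Two further ingredients make the analysis unconditional. The cost of a block is governed by the \emph{average} deviation of its Gram--Schmidt lengths (Lemma~\ref{lem:merge}), and these deviations telescope.

\subsection{Profiles}

The \emph{profile} of a basis is the sequence $\ell_j=\log|b_j^*|$ given by its Gram--Schmidt vectors. It is \emph{$\eta$-sorted} if $\ell_j\le\ell_{j'}+\eta$ for all $j<j'$. An echelon form shows the following.
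\begin{equation}\label{eq:fact}
\parbox{0.82\textwidth}{The logarithm of the covolume of a sublattice of rank $j$ is at least the sum of the $j$ smallest entries of any profile of the lattice.}
\end{equation}

\begin{lemma}\label{lem:major}
Let $\ell,\ell'$ be profiles of the same lattice of rank~$w$, with $\ell'$ being $\eta$-sorted. Then for all $j$, all real $c$ and all $\delta\ge\eta$:
\begin{enumerate}
\item $\min\ell-\eta\le\ell'_j\le\max\ell+\eta$ and $\sum|\ell'_i-c|\le\sum|\ell_i-c|+w\eta$;
\item $\ell'_1+\dots+\ell'_j\le\ell_1+\dots+\ell_j+j\eta$;
\item $\sum e^{\pm\ell'_i/\delta}\le(1+\eta^2/\delta^2)\sum e^{\pm\ell_i/\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(2) is \eqref{eq:fact} for the profile~$\ell'$. Let $\mu$ be the sequence of slopes of the greatest convex minorant of the partial sums of~$\ell'$. By \eqref{eq:fact}, $\mu$ is majorized by~$\ell$, so $\sum F(\mu_i)\le\sum F(\ell_i)$ for convex~$F$. On each linear piece of the minorant, $\ell'-\mu$ has sum zero and non-negative partial sums. As $\ell'$ is $\eta$-sorted, this implies $|\ell'_i-\mu_i|\le\eta$. This gives~(1), and (3) follows from $e^x\le1+x+x^2$ for $|x|\le1$.
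\end{proof}

Write the basis matrix as $ODM$, with $O$ orthogonal, $D=\mathrm{diag}(e^{\ell_j})$, and $M$ upper unitriangular. After every change of basis we apply Seysen's size reduction~\cite{seysen}, as in~\cite{kef}. That is, we recursively treat the two diagonal halves $M_1,M_2$ of~$M$, and then use integral column operations to reach
\[M=\begin{pmatrix}M_1&M_1E\\0&M_2\end{pmatrix},\qquad M^{-1}=\begin{pmatrix}M_1^{-1}&-EM_2^{-1}\\0&M_2^{-1}\end{pmatrix},\qquad|E_{ij}|\le1.\]
This preserves the profile and gives $\log\|M^{\pm1}\|=O(\log^2n)$. If the basis matrix and its inverse have norm $e^{\Ot(Y)}$, then the stable algorithms for QR decomposition and triangular inversion of~\cite{ddh} do this in time $\Ot(n^\omega Y)$.

Suppose that such a basis is $\eta$-sorted, and let $j$ be the last index that occurs in a lattice vector~$x$. Then $|x|\ge e^{\ell_j}$, so
\begin{equation}\label{eq:short}
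|b_i|\le e^{\eta+O(\log^2n)}|x|\qquad\text{for all }i\le j.
\end{equation}

Call an exponent $\vartheta$ \emph{feasible} if, for inputs as in Theorem~\ref{thm:lattice}, an $n(\log n)^{O(1)}$-sorted basis can be computed in time $\Ot(n^\vartheta L)$. The algorithm of Novocin, Stehl\'e and Villard~\cite{nsv} returns an LLL-reduced, hence $O(n)$-sorted, basis in time $O(n^{5+\eps}L+n^{\omega+1+\eps}L^{1+\eps})$. So $5$ is feasible.

\begin{proposition}\label{prop:boot}
If $\vartheta>\omega$ is feasible, then so is $\omega+6(\vartheta-\omega)/(\vartheta+4)$.
\end{proposition}

As $\omega\ge2$, iterating gives feasible exponents that tend to~$\omega$. With \eqref{eq:short}, this proves Theorem~\ref{thm:lattice}. The rest of the section proves the proposition.

\subsection{Sorting a window}

Let $Y\ge L$ bound all $|\ell_j|$ that occur. Suppose that the profile varies by at most $s$ on an interval $J$ of indices. The diagonal block of $DM$ on $J$ has condition number $e^{s+O(\log^2n)}$. Scale it and round it to an integer matrix, changing all lengths by a factor between $1/2$ and $3/2$. Run the algorithm of exponent $\vartheta$ on that matrix, and apply the resulting change of basis to the $b_j$ with $j\in J$.

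We call this a \emph{sorting} of~$J$. It leaves the profile outside $J$ unchanged and makes it $\gamma|J|$-sorted on~$J$, where $\gamma=(\log n)^{O(1)}$. It has \emph{cost} $\Ot(|J|^\vartheta(s+|J|))$, plus an \emph{overhead} $\Ot(n^\omega Y)$.

\begin{lemma}\label{lem:merge}
Let $W$ be an interval of length~$w$, and let $\eta=C\gamma w\log n$ with a large constant~$C$. Suppose that $|c|\le Y$, that $\sum_{j\in W}|\ell_j-c|\le\mu$, and that $\mu\ge w\eta$. Then we can make the profile $\eta$-sorted on $W$ by $\Ot(1+wY/\mu)$ sortings inside $W$ of total cost $\Ot(w^{\vartheta-1}\mu)$.
\end{lemma}

\begin{proof}
We make $O(\log n)$ sweeps, each sorting intervals of total length $O(w)$. So the sum of $\gamma|J|$ over all sortings is at most~$\eta/4$. By Lemma~\ref{lem:major}(1), we have $\sum_W|\ell_j-c|\le2\mu$ throughout.

We maintain an \emph{active} subinterval and an integer~$r$, with $|\ell_j-c|=O(\mu/r)$ on the active part. Initially all of $W$ is active and $r=\min(w,\max(1,\lfloor\mu/Y\rfloor))$. Whenever the active part has length at most~$2r$, we sort it and stop.

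Otherwise, sort intervals of length $2r$ from the left end of the active part to its right end, advancing by at most $r$ each time. An entry that is left behind was among the first $r$ of a sorted interval, and one of the last $r$ entries of that interval was at most $c+2\mu/r$. So the entry is at most $c+3\mu/r$. Deactivate the final segment that starts at the first entry above $c+4\mu/r$, if there is one; comparisons to within $1$ suffice. This segment lies in the interval sorted last. Then do the mirror image from right to left for the small entries. Now $|\ell_j-c|\le5\mu/r$ on the active part, and we double~$r$.

A segment deactivated on the right is $\eta/4$-sorted, and its entries are at least the threshold minus $1+\eta/4$. The entries that are still active at that moment never exceed the threshold by more than $1+\eta/4$, by Lemma~\ref{lem:major}(1). The same holds on the left, so the result is $\eta$-sorted.

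The stage with parameter $r$ uses $O(w/r)$ sortings. As $r\le\mu/r$, each costs $\Ot(r^{\vartheta-1}\mu)$. The bounds follow because $\vartheta\ge2$.
\end{proof}

\subsection{Alternating windows}

\begin{proof}[Proof of Proposition~\ref{prop:boot}]
We may assume that $n$ is large. Let $k=\lceil n^{(\vartheta-\omega)/(\vartheta+4)}\rceil\ge4$. We may also assume $n=kb$, by appending orthogonal vectors of length $\exp(L+n(\log n)^{C'})$ with $C'$ large and increasing $L$ accordingly. Indeed, by \eqref{eq:short} a sorted basis of the larger lattice starts with a basis of the original one.

Cut the indices into blocks $1,\dots,k$ of length~$b$. For $0\le i\le k$, let the \emph{window} $W_i$ be the union of blocks $i$ and $i+1$, where blocks $0$ and $k+1$ are empty. The windows of round $t$ are those with $i\equiv t\pmod2$. In that round we apply Lemma~\ref{lem:merge} to each of them with $0<i<k$. Here $w=2b$, so $k\eta=n(\log n)^{O(1)}$. From the second round on, the two short windows are already $\eta$-sorted.

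\emph{Number of rounds.} For $j<j'$, let $D_{jj'}=i'-i$, where $W_i\ni j$ and $W_{i'}\ni j'$ are windows of the coming round. Put $F(D)=1+D(3k-D)$, which is increasing and at most $3k^2$ on $[0,k+2]$. For $\delta\ge Ck\eta$, consider
\[\Psi=\sum_{j<j'}F(D_{jj'})\,e^{(\ell_j-\ell_{j'})/\delta}.\]
Perform a round other than the first. Pairs inside one of its windows contribute $O(k^2n^2)$ to the new value~$\Psi'$.

For two of its windows at distance $D=i'-i>0$, choose $j\in W_i$ and $j'\in W_{i'}$ independently, with probabilities proportional to the new values of $e^{\ell_j/\delta}$ and $e^{-\ell_{j'}/\delta}$. Their new distance is $D\pm1\pm1$. As both windows are $\eta$-sorted, each sign is positive with probability at most $1/2+O(\eta/\delta)$. So the new value of $F$ has expectation at most $F(D)-2+O(k\eta/\delta)$. By Lemma~\ref{lem:major}(3), the total weight of these pairs has grown by a factor at most $(1+\eta^2/\delta^2)^2$. For large~$C$, the product of these two bounds is at most $F(D)-1$. Hence
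\[\Psi'\le\big(1-1/(3k^2)\big)\Psi+O(k^2n^2).\]

If the profile is $E$-sorted, take $\delta=\max(E/(20\log n),Ck\eta)$. Then $\Psi\le n^{O(1)}$, and after $O(k^2\log n)$ rounds we have $\Psi\le n^{10}$. The profile is then $(10\delta\log n)$-sorted. So $E$ is halved until it is $O(k\eta\log n)$. Thus $T=\Ot(k^2)$ rounds give an $n(\log n)^{O(1)}$-sorted basis.

\emph{Cost.} Let $a_i$ be the mean of the profile on block~$i$. The initial profile lies in $[-L,L]$. By \eqref{eq:fact}, at all times $a_1\ge-L$ and every final segment has mean at most~$L$. So $a_k-a_1\le2L$, and the total net increase of $\Pi=\sum ia_i$ is at most $2k^2L$.

For one application of Lemma~\ref{lem:merge} to~$W_i$, let $g^-$ and $g$ be the values of $a_{i+1}-a_i$ before and after it. It increases $\Pi$ by $(g-g^-)/2$, so the sum of $g-g^-$ over all applications is at most $4k^2L$. On the other hand, the numbers $g$ of one round and $g^-$ of the next add up to $a_k-a_1\le2L$. The numbers $|g^-|$ of the first round are at most~$2L$, and always $g\ge-\eta$. Together these facts give $\sum g=\Ot(k^2L)$.

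By Lemma~\ref{lem:major}(2) we have $g^-\le g+2\eta$, so $|g^-|\le g+(g-g^-)+4\eta$. Hence also $\sum|g^-|=\Ot(k^2L)$.

After an application, the window satisfies $\sum|\ell_j-c|\le b(g+2\eta)$, where $c$ is the maximum on its first block. So each of its two blocks has total deviation at most $2b(g+2\eta)$ from its own mean. A block that has not been touched yet has total deviation at most $2bL$. In Lemma~\ref{lem:merge} we take $c=a_i$, and for $\mu$ the sum of the deviations of the two blocks plus $b|g^-|+w\eta+wL/k$. Then $\sum\mu=\Ot(bk^2L)$, and the total cost is $\Ot(k^{2-\vartheta}n^\vartheta L)$.

\emph{Overhead.} By Lemma~\ref{lem:major}(1) we can take $Y=L+O(T\eta)=\Ot(kL)$. As $\mu\ge wL/k$, each of the $\Ot(k^3)$ applications uses $\Ot(k^2)$ sortings. So the total overhead is $\Ot(k^6n^\omega L)$. Our choice of $k$ balances the two bounds and gives the stated exponent.
\end{proof}

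\section{Applications}\label{sec:app}

\subsection{Class polynomials modulo a prime}

Consider a fixed quotient of integral forms of equal degree in the~$F_i$, such as an absolute Igusa invariant, whose denominator is non-zero at the reduced CM points. A product tree turns the output of Theorem~\ref{thm:main} into the reduction of its class polynomial over $k$ in quasi-linear time. So these reductions can also be computed within the bound~\eqref{eq:time}.

\subsection{Curves of genus two with prescribed Frobenius}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Choose a prime $\mathfrak P\mid p$ of the normal closure of $K$ in~$\CC$. As $\pi$ is ordinary, $\Phi=\{\phi:\phi(\pi)\in\mathfrak P\}$ is a CM type.

A pair $(\bg,\xi)$ of this type exists \cite[Section~4]{runtime}. Finding one means finding $\bg$ such that $\bg\overline\bg$ lies in a prescribed narrow ideal class of the real quadratic subfield. We sample ideals as in the proof of Proposition~\ref{prop:eval} and test them with the continued fraction algorithm, rescaling the pair after each step to keep it small. Up to factors $\Delta^{o(1)}$, the number of trials is at most the narrow class number and each trial costs at most the regulator. So this takes expected time $\Delta_0^{1/2}\Delta^{o(1)}$.

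By Deligne~\cite{deligne} and Howe~\cite{howe}, every $A_\ag$ is the canonical lift of a principally polarized ordinary abelian surface over $\FF_q$ with Frobenius~$\pi$. This lift and its endomorphisms are defined over the Witt vectors of~$\FF_q$. So there is a homomorphism $\OO_k\to\FF_q$ with kernel $\mathfrak P\cap\OO_k$, and it extends to~$\OO_H$. The class number formula gives $h\le(\Delta_0\Delta_1)^{1/2+o(1)}$, and $1-1/(2\omega)<0.79$. Hence Theorem~\ref{thm:main} yields the moduli point of such a surface within the stated time.

The surface is geometrically simple, so it is a Jacobian. If $K=\QQ(\zeta_5)$, then the curve is a twist of $y^2=x^5+1$. Otherwise it has no extra automorphisms, and Mestre's algorithm~\cite{mestre} recovers it up to twist from its Igusa invariants. Pila's point counting algorithm~\cite{pila} selects the right twist and verifies the result in time $(\log q)^{O(1)}$. If the verification fails, we start again.
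\end{proof}

\end{document}
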